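\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Self-Avoiding Walk on Graphs of Polynomial Growth]{The Scaling Limit of Self-Avoiding Walk on Graphs of Polynomial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scaling limit of self-avoiding walk on a vertex-transitive graph of polynomial growth of degree at least five. Such a graph carries no scalar Fourier transform in general, and we first control the lace expansion by a commutator inequality instead. The expansion determines a sub-Laplacian on the asymptotic cone of the graph, which is a Carnot group. Under one explicit smallness condition we then prove that the rescaled walk converges weakly to the horizontal Brownian motion with this generator, and that the critical two-point function is asymptotic to a multiple of its Green function. On every such graph the condition holds for the weakly self-avoiding walk and for the spread-out strictly self-avoiding walk. It also holds for the nearest-neighbor strictly self-avoiding walk on Heisenberg groups of high dimension, where the limit is a Brownian motion together with its L\'evy area.
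\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper identifies the scaling limit of self-avoiding walk on vertex-transitive graphs of polynomial growth of degree $Q\geqslant5$. Seen from far away such a graph is a Carnot group. We show that the walk, rescaled by the dilations of this group, converges weakly to a horizontal Brownian motion, and that its mean-square displacement is asymptotically linear (Theorem \ref{t.main}). We also show that the critical two-point function is asymptotic to a multiple of the Green function of the limit, which is homogeneous of degree $2-Q$ (Theorem \ref{t.green}). The only further hypothesis is $\beta\mathcal B\leqslant10^{-5}$, where $\beta\in(0,1]$ is the strength of the repulsion and $\mathcal B$ is the bubble diagram of the simple random walk. This covers the weakly self-avoiding walk and the spread-out strictly self-avoiding walk on all these graphs, as well as the nearest-neighbor strictly self-avoiding walk on standard Cayley graphs of nilpotent groups of large rank.

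On $\mathbb Z^d$ with $d\geqslant5$ the corresponding theory is classical. Brydges and Spencer \cite{BS} introduced the lace expansion to prove that the weakly self-avoiding walk is diffusive. Convergence of the strictly self-avoiding walk to Brownian motion was proved by Slade \cite{Sl89} for large $d$ and by Hara and Slade \cite{HS} for all $d\geqslant5$; see \cite{MS} for spread-out walks. The asymptotics of the critical two-point function are due to Hara, van der Hofstad and Slade \cite{HHS} and to Hara \cite{Ha}. Later approaches such as \cite{BHK,DMPS} are also set on $\mathbb Z^d$. Mean-field behavior is known on some graphs of exponential growth \cite{NP,Hu}, where the walk is not diffusive. For the simple random walk, on the other hand, limit theorems on groups and graphs of polynomial growth have a long history \cite{CR,Al,IKN}. To our knowledge, no scaling limit of self-avoiding walk has been obtained on a graph of polynomial growth whose asymptotic cone is not abelian.

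The Euclidean proofs do not carry over directly. They use the Fourier transform or the lattice symmetries, which force the self-avoiding walk and the simple random walk to have the same limit up to a change of time. In our setting the kernels of the two walks do not commute, and their limiting generators need not be proportional. The limit is also a degenerate diffusion, whose coordinates in the $j$th layer live on the scale $n^{j/2}$.

We handle these issues as follows. The bound on the two-point function weighted by a squared distance, usually obtained by differentiating a Fourier transform, is deduced from the sign of one term in a double commutator (Lemma \ref{l.comm}). This bound holds for all invariant pseudometrics at once, so it also gives an infrared bound. The expansion then produces a signed transition kernel. Averaging second derivatives along horizontal lines against this kernel defines the sub-Laplacian, and we identify the limit by a martingale problem. Since the walk is not Markovian, Dynkin's formula is replaced by an approximate identity obtained by inverting a renewal equation (Lemma \ref{l.dynkin}).

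Our results are perturbative. We do not treat the strictly self-avoiding walk on every graph with $Q\geqslant5$; already on $\mathbb Z^5$ the known proof is computer-assisted. Nor do we treat the critical degree $Q=4$, which includes the three-dimensional Heisenberg group.

\section{Background and Notation}

\subsection{Graphs of polynomial growth}\label{s.graphs}
Let $X$ be a connected, locally finite, vertex-transitive simple graph with vertex set $V$, root $o$ and distance $d$, and write $|x|=d(o,x)$. We assume that the volume of a ball satisfies $v(r)\asymp r^Q$ with $Q\geqslant5$. Constants $c,C$ may depend on the graph and on the model, and may change from line to line.

Fix a closed vertex-transitive group $\mathcal A$ of automorphisms of $X$. By the theorems of Gromov and Trofimov \cite{Gr,Tr}, $\mathcal A$ has a compact open normal subgroup with finitely generated virtually nilpotent quotient. In particular $\mathcal A$ is unimodular. Moreover, it has an open normal subgroup $\mathcal A_0$ of finite index with a homomorphism $g\mapsto\bar g$, with compact open kernel, onto a finitely generated torsion-free nilpotent group $\Gamma$. By Malcev's theorem $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group. We identify this group with its Lie algebra $\n$ and denote the product by $*$. The inverse of $\xi$ is then $-\xi$.

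Write $\n=\n_1\oplus\dots\oplus\n_s$, where $\n_j\oplus\dots\oplus\n_s$ is the $j$th term of the lower central series, and fix a Euclidean norm on $\n$. Set
\[
\delta_\e\xi:=\sum_j\e^j\xi_j,\qquad \|\xi\|:=\sum_j|\xi_j|^{1/j},\qquad
\xi*_\e\eta:=\delta_\e(\delta_{1/\e}\xi*\delta_{1/\e}\eta).
\]
The product $\xi*_\e\eta$ is a polynomial in $(\e,\xi,\eta)$. At $\e=0$ it defines a Carnot group $\mathbb G=(\n,*_0)$ with horizontal layer $\n_1$, the \emph{asymptotic cone} of $X$, and $Q=\sum_j j\dim\n_j$. For $\eta\in\n$ and $0\leqslant\e\leqslant1$ we define the vector field
\[
Y^\e_\eta f(\xi):=\frac{d}{dt}\Big|_0f(\xi*_\e t\eta),\qquad Y_\eta:=Y_\eta^0 .
\]

\begin{df}
A \emph{realization} is a map $\Phi:V\to\n$ such that $\Phi(gx)=\bar g*\Phi(x)$ for $g\in\mathcal A_0$. We write $\Phi_\e:=\delta_\e\circ\Phi$ and $\gamma(x,y):=(-\Phi(x))*\Phi(y)$. A function on $V$ or $V\times V$ is \emph{periodic} if it is invariant under $\mathcal A_0$.
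\end{df}

Vertex stabilizers in $\mathcal A_0$ are compact and so have trivial image in $\Gamma$. Hence a realization can be prescribed freely at one point of each of the finitely many orbits of $\mathcal A_0$. The function $\gamma$ is periodic and antisymmetric, and
\begin{equation}\label{e.incr}
\Phi_\e(y)=\Phi_\e(x)*_\e\delta_\e\gamma(x,y).
\end{equation}
We use three standard facts. First, the Milnor--\v Svarc lemma and Guivarc'h's estimate \cite{Gu} give
\begin{equation}\label{e.qi}
c\,d(x,y)-C\leqslant\|\gamma(x,y)\|\leqslant C\,d(x,y).
\end{equation}
Second, $\Phi(V)$, counted with multiplicity, is a finite union of cosets of $\Gamma$. Thus there is a positive multiple $\mathfrak m$ of Lebesgue measure such that
\begin{equation}\label{e.riemann}
\lim_{\e\to0}\e^Q\sum_{x}\varphi(\Phi_\e(x))=\int\varphi\,d\mathfrak m,\qquad\varphi\in C_c(\n).
\end{equation}
Third, by Pansu's theorem \cite{Pa}, in the form for periodic metrics given in \cite[Section 6]{Br}, there is a continuous function $|\cdot|_\infty$ on $\n$, positive away from $0$, with $|\delta_\e\xi|_\infty=\e|\xi|_\infty$ and
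\begin{equation}\label{e.pansu}
|x|\sim|\Phi(x)|_\infty\quad\text{as }|x|\to\infty .
\end{equation}

A \emph{sub-Laplacian} on $\mathbb G$ is an operator $\frac12\sum_iY_{\eta_i}^2$, where $(\eta_i)$ is a basis of $\n_1$. It generates a \emph{horizontal Brownian motion} $B$ started at $0$, whose law is the unique solution of the martingale problem on $C_c^\infty(\n)$. The \emph{Green function} $\mathcal G$ is the density of $\int_0^\infty\mathbb P(B_t\in\cdot)\,dt$ with respect to $\mathfrak m$. It is positive and continuous away from $0$, and $\mathcal G\circ\delta_\e=\e^{2-Q}\mathcal G$; see \cite{Fo}.

\subsection{Invariant kernels}
A kernel $K$ on $V\times V$ is \emph{invariant} if it is invariant under $\mathcal A$. Unimodularity gives the mass transport principle \cite[Chapter 8]{LP}, that is, $\sum_yK(o,y)=\sum_yK(y,o)$ for invariant $K\geqslant0$.

\begin{nota}
For an invariant kernel we set
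\[
\|K\|_p:=\|K(o,\cdot)\|_{\ell^p}=\|K(\cdot,o)\|_{\ell^p},\qquad \widehat K:=\sum_yK(o,y),\qquad\tr K:=K(o,o),
\]
and $\mathcal E_K(f):=\frac12\sum_{x,y}K(x,y)(f(x)-f(y))^2$. The product $KL$ is the matrix product. Multiplication by a function of a pseudometric, as in $d^2K$ or $\one_{d>r}K$, is entrywise.
\end{nota}

We will freely use the inequalities $\|K\|_\op\leqslant\|K\|_1$,
\[
\|KL\|_p,\ \|LK\|_p\leqslant\|K\|_1\|L\|_p,\qquad \|KL\|_2,\ \|LK\|_2\leqslant\|K\|_\op\|L\|_2,
\]
and $\|KL\|_\infty\leqslant\|K\|_2\|L\|_2$. We write $K\preceq L$ for the order of self-adjoint operators on $\ell^2(V)$, and keep $\leqslant$ for the entrywise order. The bounded invariant operators form a von Neumann algebra on which $\tr$ is a finite trace. H\"older's inequality for this trace \cite{FK} gives
\begin{equation}\label{e.holder}
\|(KL)^k\|_2\leqslant\|K\|_\op^k\,(\tr L^{2k})^{1/2}\qquad\text{if }L\succeq0 .
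\end{equation}
The next fact is also standard; see \cite[Section 5]{AL} for its use with random walks.

\begin{lem}\label{l.trace}
Let $0\preceq K\preceq L$ be bounded invariant operators. Then $\tr\varphi(L)\leqslant\tr\varphi(K)$ for every nonincreasing $\varphi:[0,\infty)\to[0,\infty]$.
\end{lem}

\begin{proof}
Let $P=\one_{[0,t]}(L)$ and $P'=\one_{[0,t]}(K)$. A nonzero $f$ with $Pf=f$ and $P'f=0$ would satisfy $t\|f\|^2<\langle f,Kf\rangle\leqslant t\|f\|^2$. So the polar decomposition of $P'P$ gives an invariant partial isometry $U$ with $U^*U=P$ and $UU^*\preceq P'$. Hence $\tr P\leqslant\tr P'$ for all $t$, which implies the claim.
\end{proof}

Let $D$ be the transition kernel of the simple random walk, and let $\mu$ be its spectral measure at $o$. Varopoulos' bound $D^n(o,o)\leqslant Cn^{-Q/2}$ (see \cite[Section 14]{Wo}) implies
\begin{equation}\label{e.spec}
\mu([1-t,1])\leqslant Ct^{Q/2}.
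\end{equation}
Since $Q\geqslant5$, it also implies that the \emph{bubble diagram}
\[
\mathcal B=\mathcal B(X):=\sum_{n\geqslant2}(n-1)D^n(o,o)=\int\frac{\lambda^2}{(1-\lambda)^2}\,\mu(d\lambda)
\]
is finite. Note that $\|D\|_2^2=D^2(o,o)\leqslant\mathcal B$.

\subsection{Self-avoiding walk and the lace expansion}
Fix $\beta\in(0,1]$. For a path $\omega=(\omega_0,\dots,\omega_n)$ in $X$, set
\[
D(\omega):=\prod_{i=1}^nD(\omega_{i-1},\omega_i),\quad U_{st}:=-\beta\one_{\omega_s=\omega_t},\quad
W(\omega):=D(\omega)\prod_{0\leqslant s<t\leqslant n}(1+U_{st}).
\]
Let $C_n(x,y)$ be the sum of $W$ over the $n$-step paths from $x$ to $y$, and let $c_n:=\widehat C_n$.

\begin{df}
The \emph{self-avoiding walk} of length $n$ is the probability measure $\mathbb P_n(\omega):=W(\omega)/c_n$ on the $n$-step paths from $o$. Its \emph{two-point function} is $G_z:=\sum_{n\geqslant0}z^nC_n$. We write $H_z:=G_z-I$ and $\chi(z):=\widehat G_z$.
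\end{df}

For $\beta=1$ this is the uniform measure on self-avoiding paths. Cutting a path into pieces can only increase its weight, so $C_{n+k}\leqslant C_nC_k$. It follows that $z_c:=\lim c_n^{-1/n}$ exists in $[1,\infty)$, and that $b_n:=z_c^nc_n\geqslant1$. In particular $\chi(z)\to\infty$ as $z\uparrow z_c$.

\begin{assumption}\label{a.small}
From Section \ref{s.laplace} on we assume that $\beta\mathcal B\leqslant10^{-5}$.
\end{assumption}

\begin{prop}\label{p.examples}
Assumption \ref{a.small} holds in each of the following cases.
\begin{enumerate}
\item The graph $X$ is arbitrary and $\beta$ is small enough.
\item $\beta=1$, and an arbitrary $X$ is replaced by the graph $X_L$ in which distinct vertices at distance at most $L$ are adjacent, with $L$ large enough.
\item $\beta=1$, and $X$ is the Cayley graph of a nilpotent group with generators $s_1^{\pm1},\dots,s_m^{\pm1}$, where some homomorphism sends $s_1,\dots,s_m$ to a basis of $\mathbb Z^m$ and $m$ exceeds an absolute constant.
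\end{enumerate}
\end{prop}

\begin{proof}
The first case is clear. For the second, let $D_L$ be the transition kernel of $X_L$. For $x,y$ adjacent in $X$, average the inequality
\[
(f(x)-f(y))^2\leqslant2(f(x)-f(u))^2+2(f(y)-f(u))^2
\]
over all $u$ with $d(x,u)\leqslant L-1$. This gives $\mathcal E_D\leqslant4\frac{v(L)}{v(L-1)}\mathcal E_{D_L}\leqslant4v(1)\mathcal E_{D_L}$. By Lemma \ref{l.trace}, for every $t>0$,
\[
\mathcal B(X_L)\leqslant\frac{t^{-2}}{v(L)-1}+C\int_{1-\lambda<Ct}(1-\lambda)^{-2}\mu(d\lambda),
\]
with $C$ independent of $L$. Hence $\mathcal B(X_L)\to0$.

In the third case the walk projects to the simple random walk on $\mathbb Z^m$, so $\mathcal B\leqslant\mathbb E[\lambda_m^2(1-\lambda_m)^{-2}]$, where $\lambda_m$ is the mean of the cosines of $m$ independent uniform angles. We have $\mathbb E\lambda_m^4=O(m^{-2})$. Also $\mathbb E(1-\lambda_m)^{-4}$ is finite for $m=9$ and is nonincreasing in $m$ by Jensen's inequality. So $\mathcal B=O(1/m)$ by Cauchy--Schwarz.
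\end{proof}

We now recall the lace expansion \cite{BS}, \cite[Chapter 3]{Sl06}. Its identities concern only the self-intersections of a path, so they hold on any graph. A set $\mathsf S$ of pairs $st$ with $0\leqslant s<t\leqslant m$ is \emph{connected} if the open intervals $(s,t)$ cover $(0,m)$. For a path of length $m\geqslant2$ let
\[
\pi(\omega):=D(\omega)\sum_{\mathsf S\text{ connected}}\ \prod_{st\in\mathsf S}U_{st}.
\]
Expand the product in $W$ and single out the last connected component. For a path of length $n\geqslant1$ this gives
\begin{equation}\label{e.lace}
W(\omega)=W(\omega[0,n-1])D(\omega_{n-1},\omega_n)+\sum_{m=2}^nW(\omega[0,n-m])\,\pi(\omega[n-m,n]).
\end{equation}

\begin{nota}
Let $\pi_m(x,y)$ and $\bar\pi_m(x,y)$ be the sums of $\pi(\omega)$ and of $|\pi(\omega)|$ over the $m$-step paths from $x$ to $y$. Set
\[
\Pi_z:=\sum_{m\geqslant2}z^m\pi_m,\quad\bar\Pi_z:=\sum_{m\geqslant2}z^m\bar\pi_m,\quad J_z:=zD+\Pi_z,\quad\theta(z):=\beta\|H_z\|_2\|G_z\|_2 .
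\]
\end{nota}

All these kernels are invariant under every automorphism of $X$, and they are symmetric by reversal of paths.

\section{The Limiting Sub-Laplacian and the Heisenberg Groups}\label{s.laplace}

In this section we construct the generator of the scaling limit from the kernel $J:=J_{z_c}$, and we describe it for the Heisenberg groups.

\subsection{The critical kernel}
The following theorem, proved in Section \ref{s.proofconv}, contains what we need about convergence of the expansion.

\begin{thm}\label{t.conv}
For $0\leqslant z\leqslant z_c$ we have $\theta(z)\leqslant1/10$ and
\begin{align}
&\sum_{m\geqslant2}mz^m\|\bar\pi_m\|_1\leqslant\tfrac14,\label{e.time}\\
&\|\rho^2\bar\Pi_z\|_1\leqslant\tfrac z3\|\rho^2D\|_1\quad\text{for every invariant pseudometric }\rho.\label{e.space}
\end{align}
For $z<z_c$ we have $G_z=(I-J_z)^{-1}$ and $1-\widehat J_z=\chi(z)^{-1}$, and for $f\in\ell^2(V)$,
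\begin{equation}\label{e.ir}
\langle f,G_z^{-1}f\rangle=\chi(z)^{-1}\|f\|^2+\mathcal E_{J_z}(f),\qquad
\tfrac{2z}3\mathcal E_D(f)\leqslant\mathcal E_{J_z}(f)\leqslant\tfrac{4z}3\mathcal E_D(f).
\end{equation}
\end{thm}

\begin{nota}
Let $a_1:=z_cD$ and $\bar a_1:=z_c$. For $m\geqslant2$ let $a_m:=z_c^m\pi_m$ and $\bar a_m:=z_c^m\|\bar\pi_m\|_1$. Finally, let $r_i:=\sum_{m>i}\widehat a_m$ for $i\geqslant0$.
\end{nota}

Thus $J=\sum a_m$, $\|d^2J\|_1<\infty$ and $\sum m\bar a_m<\infty$. Letting $z\uparrow z_c$ gives $r_0=\widehat J=1$, and \eqref{e.time} gives $\sum_{i\geqslant1}|r_i|\leqslant1/4$. So the sequence $r$ has a convolution inverse $(q_i)_{i\geqslant0}$ with $\sum|q_i|\leqslant4/3$. We set $A:=\sum q_i$.

\begin{cor}\label{c.count}
We have $1\leqslant b_n\leqslant4/3$ and $b_n\to A$.
\end{cor}

\begin{proof}
For $0\leqslant t<1$ we have $\chi(tz_c)^{-1}=1-\sum\widehat a_mt^m=(1-t)\sum r_it^i$. Hence $b_n=q_0+\dots+q_n$.
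\end{proof}

\subsection{The sub-Laplacian}
For a periodic function $u$ on $V$, let $\mathcal Pu$ be its average over the orbits of $\mathcal A_0$. For a periodic kernel $K$, let $\widetilde K(x,y)$ be the average of $K(gx,gy)$ over $g\in\mathcal A/\mathcal A_0$. This kernel is invariant, and $\sum_y\widetilde K(o,y)=\mathcal P\sum_yK(\cdot,y)$. Mass transport therefore gives
\begin{equation}\label{e.mtp}
\mathcal P\sum_yK(\cdot,y)=\mathcal P\sum_yK(y,\cdot)
\end{equation}
whenever the sums converge absolutely.

Suppose next that $u:V\to\mathbb R$ has periodic increments, and let $K(x,y)=(u(y)-u(x))^2$. Then $\widetilde K^{1/2}$ is an invariant pseudometric. By \eqref{e.space} and $z_c\geqslant1$,
\begin{equation}\label{e.pos}
\mathcal P\sum_yJ(\cdot,y)(u(y)-u(\cdot))^2\geqslant\tfrac23\,\mathcal P\sum_yD(\cdot,y)(u(y)-u(\cdot))^2 .
\end{equation}
This lets us use harmonic realizations, as in \cite{KS,IKN}, even though $J$ is signed.

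\begin{lem}\label{l.harm}
For every periodic $w$ with $\mathcal Pw=0$ there is a unique periodic $u$ with $\mathcal Pu=0$ and $(I-J)u=w$. Moreover, there is a realization which is \emph{harmonic}, meaning that $\sum_yJ(x,y)\gamma_1(x,y)=0$ for all $x$.
\end{lem}

\begin{proof}
By \eqref{e.mtp}, $I-J$ is a symmetric operator on the finite-dimensional space of periodic functions. Its quadratic form is half the left side of \eqref{e.pos}, so its kernel consists of the constants. This proves the first claim.

Given any realization $\Phi$, the function $w=\sum_yJ(\cdot,y)\gamma_1(\cdot,y)$ has $\mathcal Pw=0$ by \eqref{e.mtp} and antisymmetry. Solve $(I-J)u=w$ with values in $\n_1$. Replacing $\Phi$ by $\Phi*u$ adds $u(y)-u(x)$ to $\gamma_1(x,y)$, so the new realization is harmonic.
\end{proof}

\begin{df}\label{d.L}
With a harmonic realization, define for $f\in C_c^\infty(\n)$
\[
\mathcal Lf(\xi):=\frac A2\,\mathcal P\sum_yJ(\cdot,y)\,\frac{d^2}{dt^2}\Big|_0f\big(\xi*_0t\gamma_1(\cdot,y)\big).
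\]
\end{df}

\begin{prop}
The operator $\mathcal L$ is a sub-Laplacian on $\mathbb G$.
\end{prop}

\begin{proof}
It suffices to show that the form $\ell\mapsto\mathcal P\sum_yJ(\cdot,y)\ell(\gamma_1(\cdot,y))^2$ is positive definite on $\n_1^*$. Apply \eqref{e.pos} to $u(x)=\ell(\Phi(x)_1)$. The right side vanishes only if $u$ is constant. Since the projection of $\Gamma$ spans $\n_1$, this forces $\ell=0$.
\end{proof}

Gordina and Laetsch \cite{GL} obtain a sub-Laplacian as an average of second derivatives along horizontal geodesics, by applying Kurtz's method \cite{Ku} of averaging out a fast variable. We use the same method in the next proposition. Here the fast variable is the orbit of the current vertex, and the average is signed.

\begin{prop}\label{p.test}
Let $\Phi$ be harmonic and $f\in C_c^\infty(\n)$. There are functions $f_\e$ on $V$ with Lipschitz constant $O(\e)$ such that, uniformly on $V$ as $\e\to0$,
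\[
f_\e-f\circ\Phi_\e\to0,\qquad A\e^{-2}(J-I)f_\e-(\mathcal Lf)\circ\Phi_\e\to0 .
\]
\end{prop}

\begin{proof}
The function $(\e,\xi,\eta)\mapsto f(\xi*_\e\eta)$ is smooth. For $0\leqslant\e\leqslant1$ and $\|\eta\|\leqslant1$ it vanishes unless $\xi$ lies in a fixed compact set. Since $|\eta_j|\leqslant\|\eta\|^j$, Taylor's formula gives, uniformly in $\e$ and $\xi$,
\[
f(\xi*_\e\eta)-f(\xi)=\big(Y^\e_{\eta_1}+Y^\e_{\eta_2}+\tfrac12(Y^\e_{\eta_1})^2\big)f(\xi)+O\big(\|\eta\|^2\min(1,\|\eta\|)\big).
\]
This also holds for $\|\eta\|>1$, where every term is $O(\|\eta\|^2)$. In the same way the left side is $O(\|\eta\|)$. So by \eqref{e.incr} and \eqref{e.qi},
\begin{equation}\label{e.lip}
\operatorname{Lip}(\varphi\circ\Phi_\e)=O(\e)\qquad\text{for every }\varphi\in C_c^\infty(\n).
\end{equation}

Take $\xi=\Phi_\e(x)$ and $\eta=\delta_\e\gamma(x,y)$, and sum against $J(x,y)$. The term of order $\e$ vanishes because $\Phi$ is harmonic. The remainder is $o(\e^2)$ by dominated convergence, since $\|d^2J\|_1<\infty$. Thus, uniformly in $x$,
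\[
\e^{-2}(J-I)(f\circ\Phi_\e)(x)=\mathcal L_xf(\Phi_\e(x))+o(1),
\]
where
\[
\mathcal L_x:=\sum_yJ(x,y)\big(Y_{\gamma_2(x,y)}+\tfrac12Y_{\gamma_1(x,y)}^2\big).
\]
The operator $\mathcal L_x$ is periodic in $x$. Its average is $A^{-1}\mathcal L$, because the term with $\gamma_2$ averages to zero by \eqref{e.mtp} and antisymmetry.

By Lemma \ref{l.harm} there is $\psi(x,\xi)$, periodic in $x$ and of class $C_c^\infty$ in $\xi$, with
\[
(I-J)\psi(\cdot,\xi)(x)=\mathcal L_xf(\xi)-A^{-1}\mathcal Lf(\xi).
\]
Set $f_\e(x):=f(\Phi_\e(x))+\e^2\psi(x,\Phi_\e(x))$. By \eqref{e.lip}, replacing $\Phi_\e(y)$ with $\Phi_\e(x)$ in $\sum_yJ(x,y)\psi(y,\Phi_\e(y))$ changes this sum by $O(\e)$. All three claims follow.
\end{proof}

\subsection{An example: the Heisenberg groups}
Equip $\mathbb R^k\times\mathbb R^k\times\mathbb R$ with the product
\[
(x,y,u)*(x',y',u')=\big(x+x',\,y+y',\,u+u'+\tfrac12(x\cdot y'-y\cdot x')\big).
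\]
Let $\Gamma$ be generated by the points $(\pm e_i,0,0)$ and $(0,\pm e_i,0)$, and let $X$ be its Cayley graph. Then $Q=2k+2$. By Proposition \ref{p.examples}, Assumption \ref{a.small} holds for $k\geqslant2$ and small $\beta$, and for large $k$ and $\beta=1$. We may take $\mathcal A=\mathcal A_0=\Gamma$, and the inclusion is a harmonic realization.

The kernel $J$ is invariant under permutations of the indices and under each rotation $(x_i,y_i)\mapsto(-y_i,x_i)$. Hence, for some $\sigma>0$,
\[
\mathcal L=\frac{\sigma^2}2\sum_{i=1}^k\Big\{\Big(\partial_{x_i}-\frac{y_i}2\partial_u\Big)^2+\Big(\partial_{y_i}+\frac{x_i}2\partial_u\Big)^2\Big\}.
\]
Theorem \ref{t.main} below says that $(x/\sqrt n,\,y/\sqrt n,\,u/n)$, evaluated along the self-avoiding walk, converges to
\[
\Big(\sigma B'_t,\ \sigma B''_t,\ \frac{\sigma^2}2\int_0^t\big(B'\cdot dB''-B''\cdot dB'\big)\Big),
\]
where $B'$ and $B''$ are independent standard Brownian motions in $\mathbb R^k$.

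\section{Weak Convergence and the Two-Point Function}

We first bound the moments of the walk and then identify its limit. The main results are Theorems \ref{t.main} and \ref{t.green}. For real $M\geqslant1$ we write $R_M$ for $G_z$ at $z=z_ce^{-1/M}$. By Corollary \ref{c.count}, $M\leqslant\|R_M\|_1\leqslant3M$.

\subsection{Moments of the displacement}
As in \cite{Sl89}, Corollary \ref{c.count} allows us to decouple pieces of the walk. Cut $[0,n]$ into $k$ consecutive intervals of lengths $n_1,\dots,n_k$, and let $F_i\geqslant0$ be an invariant function of the $i$th piece of the path. Then
\begin{equation}\label{e.dom}
\mathbb E_n\prod_{i=1}^kF_i\leqslant(4/3)^k\prod_{i=1}^k\mathbb E_{n_i}F_i .
\end{equation}

\begin{prop}\label{p.moments}
For every $p>0$ we have $\mathbb E_n|\omega_n|^p\leqslant C_pn^{p/2}$.
\end{prop}

\begin{proof}
For $r\geqslant1$ let $f(x)=(1-|x|/r)_+$. Since $v(r)\asymp r^Q$, we have $\mathcal E_D(f)\leqslant Cr^{-2}\|f\|^2$. Let $z=z_ce^{-1/n}$ and $P=R_n/\chi(z)$, which is a symmetric Markov kernel. By \eqref{e.ir}, $P$ is a positive invertible operator, so $I-P\preceq P^{-1}-I$. Also $f(x)f(y)=0$ when $d(x,y)\geqslant2r$. Therefore
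\[
\|\one_{d\geqslant2r}P\|_1\|f\|^2\leqslant\mathcal E_P(f)=\langle f,(I-P)f\rangle\leqslant\chi(z)\mathcal E_{J_z}(f)\leqslant Cnr^{-2}\|f\|^2 .
\]
It follows that $\sum_{k\leqslant n}\mathbb P_k(|\omega_k|\geqslant2r)\leqslant Cn^2r^{-2}$. By \eqref{e.dom},
\[
\mathbb P_n(|\omega_n|\geqslant4r)\leqslant C\,\mathbb P_k(|\omega_k|\geqslant2r)+C\,\mathbb P_{n-k}(|\omega_{n-k}|\geqslant2r).
\]
Averaging over $0\leqslant k\leqslant n$ gives $\mathbb P_n(|\omega_n|\geqslant4r)\leqslant Cnr^{-2}$. This proves the claim for $p<2$.

Now let $p\geqslant5/2$, and suppose that the claim holds for $p-1$. Bisect $[0,n]$ repeatedly, as evenly as possible, down to unit intervals. At each bisection apply
\[
(u+w)^p\leqslant u^p+w^p+C_p(u^{p-1}w+uw^{p-1})
\]
to the displacements $u,w$ of the two halves. In generation $j$ at most $2^j$ intervals are bisected, each of length at most $2^{1-j}n$. By \eqref{e.dom} and the hypothesis,
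\[
\mathbb E_n|\omega_n|^p\leqslant n+C\sum_{j\geqslant0}2^j(2^{-j}n)^{p/2}\leqslant Cn^{p/2}.
\]
Induction over $p=5/2,7/2,\dots$ completes the proof.
\end{proof}

\subsection{Convergence to horizontal Brownian motion}
Let $\Psi$ be a function of the first $j$ steps of a path from $o$. For bounded $h:V\to\mathbb R$ set
\[
T_k(h):=b_k\,\mathbb E_k[\Psi\,h(\omega_k)]\quad\text{for }k\geqslant j,\qquad T_k(h):=0\quad\text{for }k<j .
\]

\begin{lem}\label{l.dynkin}
Let $\Psi$, $h$ and $j\leqslant k\leqslant k'\leqslant n$ depend on $n$. Suppose that $\|\Psi\|_\infty$, $\|h\|_\infty$ and $n\|(J-I)h\|_\infty$ are bounded, that $\operatorname{Lip}(h)\to0$, and that $k-j\to\infty$. Then, as $n\to\infty$,
\[
T_{k'}(h)-T_k(h)=A\sum_{i=k+1}^{k'}T_i\big((J-I)h\big)+o(1).
\]
\end{lem}

\begin{proof}
For $l\in\mathbb Z$ let $e_l:=T_l(h)-\sum_{m\geqslant1}T_{l-m}(a_mh)$. Then $e_l=0$ for $l<j$, and $e_j$ is bounded. For $l>j$ insert \eqref{e.lace} in $T_l(h)$. If $m\leqslant l-j$, then $\Psi$ does not depend on the last $m$ steps, and the $m$th term is exactly $T_{l-m}(a_mh)$. Each other term is at most $Cb_{l-m}\bar a_m$ in absolute value. Hence
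\[
|e_l|\leqslant C\sum_{m>l-j}\bar a_m .
\]
Since $\sum m\bar a_m<\infty$, the sums $E_l:=\sum_{i\leqslant l}e_i$ are uniformly bounded, and $E_l-E_\infty\to0$ as $l-j\to\infty$, uniformly in $n$.

Let $h_m:=a_mh-\widehat a_mh$, so that $\sum_mh_m=(J-I)h$. The kernel $a_m$ vanishes at distances larger than $m$, and thus
\[
\|h_m\|_\infty\leqslant\bar a_m\min\big(2\|h\|_\infty,\,m\operatorname{Lip}(h)\big).
\]
By dominated convergence $\sum_mm\|h_m\|_\infty\to0$. Now sum the identity
\[
T_i(h)-\sum_m\widehat a_mT_{i-m}(h)=e_i+\sum_mT_{i-m}(h_m)
\]
over $i\leqslant l$. With $S_l:=\sum_{i\leqslant l}T_i((J-I)h)$ we obtain
\[
\sum_{i\geqslant0}r_iT_{l-i}(h)=E_l+S_l-\sum_m\sum_{l-m<i\leqslant l}T_i(h_m)=E_l+S_l+o(1),
\]
uniformly in $l$. Convolving with $q$ gives
\[
T_l(h)=\sum_{i\geqslant0}q_i(E_{l-i}+S_{l-i})+o(1).
\]
Take $l=k$ or $l=k'$. The differences $E_{l-i}-E_\infty$ and $S_{l-i}-S_l$ are uniformly bounded, and they tend to zero for each fixed $i$. Since $q$ is summable, $T_l(h)=A(E_\infty+S_l)+o(1)$. Subtracting these two formulas proves the lemma.
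\end{proof}

We can now prove the scaling limit.

\begin{thm}\label{t.main}
Suppose that Assumption \ref{a.small} holds, and let $\Phi$ be any realization. Under $\mathbb P_n$ the processes
\[
Z^n_t:=\delta_{1/\sqrt n}\,\Phi(\omega_{\lfloor nt\rfloor}),\qquad0\leqslant t\leqslant1,
\]
converge weakly in the Skorokhod space to the horizontal Brownian motion $B$ on $\mathbb G$ generated by $\mathcal L$. Moreover, for every $p>0$,
\[
\lim_{n\to\infty}n^{-p/2}\,\mathbb E_n|\omega_n|^p=\mathbb E|B_1|_\infty^p\in(0,\infty).
\]
\end{thm}

\begin{proof}
Let $\e=n^{-1/2}$. Proposition \ref{p.moments} and \eqref{e.dom} give $\mathbb E_nd(\omega_i,\omega_j)^4\leqslant C|i-j|^2$. By Kolmogorov's chaining argument the variables
\[
\max_{i<j}\ \e\,d(\omega_i,\omega_j)\big((j-i)/n\big)^{-1/8}
\]
are tight. The products $*_\e$ are equicontinuous on bounded sets. So by \eqref{e.incr} and \eqref{e.qi}, the sequence $Z^n$ is tight, and each limit point is continuous and starts at $0$. Two realizations differ by right multiplication with a function taking finitely many values, so they give the same limit points. We may thus assume that $\Phi$ is harmonic.

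Fix $0\leqslant s<t<1$ and $f\in C_c^\infty(\n)$. Let $\Psi$ be a bounded continuous function of the values of $Z^n$ at finitely many fixed times in $[0,s]$. Put $j=\lfloor ns\rfloor$, $j'=\lfloor nt\rfloor$ and $\ell=\lfloor n^{1/4}\rfloor$. We claim that if $h$ is bounded uniformly in $n$ and $\operatorname{Lip}(h)=O(\e)$, then
\begin{equation}\label{e.transfer}
b_n\,\mathbb E_n[\Psi\,h(\omega_i)]=T_{i+\ell}(h)+o(1)\quad\text{uniformly for }j\leqslant i\leqslant j'.
\end{equation}
It suffices to check this along an arbitrary sequence $i=i(n)$. Apply Lemma \ref{l.dynkin} to the function $\Psi h(\omega_i)$ of the first $i$ steps, the constant test function $1$, and the times $i+\ell$ and $n$. As $(J-I)1=0$, the left side of \eqref{e.transfer} equals $b_{i+\ell}\mathbb E_{i+\ell}[\Psi h(\omega_i)]+o(1)$. Replacing $\omega_i$ by $\omega_{i+\ell}$ costs $O(\e\ell)=o(1)$, which proves the claim.

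Next apply Lemma \ref{l.dynkin} to $\Psi$ and to the function $f_\e$ of Proposition \ref{p.test}. This gives
\[
T_{j'+\ell}(f\circ\Phi_\e)-T_{j+\ell}(f\circ\Phi_\e)=\frac1n\sum_{i=j+1}^{j'}T_{i+\ell}\big((\mathcal Lf)\circ\Phi_\e\big)+o(1).
\]
By \eqref{e.lip} we can use \eqref{e.transfer} in every term. We obtain
\[
\mathbb E_n\Big[\Psi\Big(f(Z^n_t)-f(Z^n_s)-\int_s^t\mathcal Lf(Z^n_u)\,du\Big)\Big]\longrightarrow0 .
\]
Thus every limit point solves the martingale problem for $\mathcal L$ on $[0,1)$, and by continuity it has the law of $B$.

Finally, \eqref{e.pansu} shows that $n^{-1/2}|\omega_n|$ converges in law to $|B_1|_\infty$. Proposition \ref{p.moments} gives uniform integrability of all its powers.
\end{proof}

\subsection{The critical two-point function}
In this subsection $G:=G_{z_c}$. Theorem \ref{t.conv} gives $\|G\|_2<\infty$. Theorem \ref{t.main} will determine the local averages of $G$, so we need upper bounds and an equicontinuity estimate. By \eqref{e.ir} we have $R_M^{-1}\succeq c(M^{-1}I+I-D)$. Lemma \ref{l.trace} and \eqref{e.spec} then give, for each integer $k>Q/2$,
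\begin{equation}\label{e.powers}
\|R_M^k\|_\infty=\tr R_M^k\leqslant C_k\int(M^{-1}+1-\lambda)^{-k}\mu(d\lambda)\leqslant C_kM^{k-Q/2}.
\end{equation}
The equality holds because $R_M^k$ is a positive operator with constant diagonal.

\begin{lem}\label{l.upper}
For $M\geqslant1$ and $x\neq o$,
\[
G(o,x)\leqslant C|x|^{2-Q},\qquad R_M(o,x)\leqslant CM|x|^{-Q},\qquad\Big\|\sum_{n\geqslant M}z_c^nC_n\Big\|_\infty\leqslant CM^{1-Q/2}.
\]
\end{lem}

\begin{proof}
Let $k=2Q$. An $n$-step path can be cut into $k$ pieces in $\binom{n+k-1}{k-1}$ ways, so
\[
K_M:=\sum_{M\leqslant n<2M}z_c^nC_n\leqslant CM^{1-k}R_M^k .
\]
By \eqref{e.powers}, $\|K_M\|_\infty\leqslant CM^{1-Q/2}$.

In each term of $R_M^k(o,x)$ one of the $k$ factors has displacement at least $|x|/k$. Proposition \ref{p.moments} with $p=Q$ gives
\[
\|\one_{d\geqslant|x|/k}R_M\|_1\leqslant CM^{1+Q/2}|x|^{-Q}.
\]
At least $Q$ factors lie on one side of this factor. Bound their product by \eqref{e.powers}, and bound the remaining factors in $\ell^1$. This gives $R_M^k(o,x)\leqslant CM^k|x|^{-Q}$, and so $K_M(o,x)\leqslant CM|x|^{-Q}$. The three claims follow by summing the two bounds on $K_M$ over dyadic scales.
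\end{proof}

The next estimate is proved in Section \ref{s.prooftail}.

\begin{lem}\label{l.tail}
As $r\to\infty$, $\|\one_{d\geqslant r}\bar\Pi_{z_c}\|_1=o(r^{2-Q})$.
\end{lem}

\begin{prop}\label{p.equi}
We have
\[
\lim_{\kappa\to0}\ \limsup_{|x|\to\infty}\ \sup_{d(x,y)\leqslant\kappa|x|}|x|^{Q-2}\,|G(o,x)-G(o,y)|=0 .
\]
\end{prop}

\begin{proof}
Write $R=R_M$, and set $\Delta:=\sum_m(1-e^{-m/M})a_m$ and $S:=\Delta R$. Then $\|\Delta\|_1\leqslant C/M$, $\|S\|_1\leqslant C$ and $|\Delta|\leqslant z_cD+\bar\Pi_{z_c}$. By dominated convergence $G=I+GJ$. Since $R^{-1}=I-J+\Delta$, it follows that $G=R+GS$. Iterating,
\begin{equation}\label{e.resolvent}
G=\sum_{j=0}^{2Q}RS^j+GS^{2Q+1}.
\end{equation}

In each term of $RS^j(o,x)$ one of the $2j+1$ factors has displacement at least $|x|/(2j+1)$. If it is a factor $R$, bound it by Lemma \ref{l.upper} and bound all other factors in $\ell^1$. If it is a factor $\Delta$, bound it by Lemma \ref{l.tail}, bound the first and the last factor by $\|R\|_2\leqslant\|G\|_2$, and bound the others in $\ell^1$. In both cases the other $\ell^1$ norms pair off as $\|\Delta\|_1\|R\|_1\leqslant C$. Hence, uniformly in $M$,
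\begin{equation}\label{e.short}
\sum_{j=0}^{2Q}|RS^j(o,x)|\leqslant CM|x|^{-Q}+o(|x|^{2-Q}).
\end{equation}

We now show that the last term of \eqref{e.resolvent} varies slowly. By \eqref{e.holder} and \eqref{e.powers}, $\|S^Q\|_2\leqslant CM^{-Q/4}$. By Lemma \ref{l.upper},
\[
\|\one_{d\leqslant\sqrt M}G\|_1\leqslant CM,\qquad\|\one_{d>\sqrt M}G\|_2\leqslant CM^{1-Q/4}.
\]
Together with $\|S^Q\|_1\leqslant C$, these bounds give $\|GS^Q\|_2\leqslant CM^{1-Q/4}$.

Let $K=S^{Q+1}$. Then $K(o,\cdot)=Rw$, where $w=(S^Q\Delta)(o,\cdot)$ has $\ell^2$ norm at most $CM^{-1-Q/4}$. Mass transport and \eqref{e.ir} give, for every $x$,
\[
\sum_{y}D(x,y)\sum_u\big(K(u,x)-K(u,y)\big)^2=2\mathcal E_D(Rw)\leqslant C\langle Rw,w\rangle\leqslant CM^{-1-Q/2}.
\]
By Cauchy--Schwarz, the function $(GS^QK)(o,\cdot)$ has Lipschitz constant at most $CM^{(1-Q)/2}$.

Take $M=\tau|x|^2$ with $\tau>0$ fixed, and let $\kappa\leqslant1/2$. By \eqref{e.resolvent} and \eqref{e.short}, the upper limit in the statement is at most $C\tau+C\kappa\tau^{(1-Q)/2}$. Let $\kappa\to0$ and then $\tau\to0$.
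\end{proof}

\begin{thm}\label{t.green}
Suppose that Assumption \ref{a.small} holds. Let $\Phi$ be any realization and let $\mathcal G$ be the Green function of $\mathcal L$. Then
\[
G_{z_c}(o,x)\sim A\,\mathcal G(\Phi(x))\qquad\text{as }|x|\to\infty .
\]
In particular, $G_{z_c}(o,x)\asymp|x|^{2-Q}$.
\end{thm}

\begin{proof}
Let $\varphi\in C_c(\n)$ be nonnegative. Then
\[
\e^2\sum_yG(o,y)\varphi(\Phi_\e(y))=\e^2\sum_{n\geqslant0}b_n\,\mathbb E_n\varphi(\Phi_\e(\omega_n)).
\]
Recall that $\delta_{\sqrt u}B_1$ has the law of $B_u$. By Theorem \ref{t.main} and Corollary \ref{c.count}, the sum over $n<t\e^{-2}$ converges to $A\int_0^t\mathbb E\varphi(B_u)\,du$. By Lemma \ref{l.upper} and \eqref{e.riemann}, the rest is at most $Ct^{1-Q/2}$. Hence
\begin{equation}\label{e.avg}
\e^Q\sum_y\e^{2-Q}G(o,y)\,\varphi(\Phi_\e(y))\longrightarrow A\int\varphi\,\mathcal G\,d\mathfrak m .
\end{equation}

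Now let $|x|\to\infty$ along a sequence, and set $\e=1/|x|$. By \eqref{e.qi} we may pass to a subsequence along which $\Phi_\e(x)\to\xi\neq0$. Given $\kappa>0$, choose $\varphi$ with $\int\varphi\,d\mathfrak m=1$ and with support sufficiently close to $\xi$. By \eqref{e.incr} and \eqref{e.qi}, all $y$ contributing to \eqref{e.avg} eventually satisfy $d(x,y)\leqslant\kappa|x|$. Letting $\kappa\to0$ and shrinking the support, we deduce from \eqref{e.avg}, \eqref{e.riemann} and Proposition \ref{p.equi} that $\e^{2-Q}G(o,x)\to A\mathcal G(\xi)$. Finally, $\e^{2-Q}\mathcal G(\Phi(x))=\mathcal G(\Phi_\e(x))\to\mathcal G(\xi)>0$, which proves the theorem.
\end{proof}

\section{Proofs}

\subsection{The Proof of Theorem \ref{t.conv}}\label{s.proofconv}
We use the resummation over laces from \cite{BS}; see \cite[Chapters 3 and 4]{Sl06}. For a path of length $m$ it states that
\begin{equation}\label{e.laces}
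\pi(\omega)=D(\omega)\sum_{\mathsf L}\ \prod_{st\in\mathsf L}U_{st}\prod_{st\in\mathcal C(\mathsf L)}(1+U_{st}),
\end{equation}
where $\mathsf L$ runs over the laces on $[0,m]$ and $\mathcal C(\mathsf L)$ is the set of pairs compatible with $\mathsf L$. There is one lace with a single pair, namely $\{0m\}$, and all other pairs are compatible with it. A lace with $N\geqslant2$ pairs $s_1t_1,\dots,s_Nt_N$ is given by times
\[
0=s_1<s_2<t_1\leqslant s_3<t_2\leqslant\dots\leqslant s_N<t_{N-1}<t_N=m .
\]
These times cut $[0,m]$ into $2N-1$ intervals, of which only those numbered $3,5,\dots,2N-3$ can have length zero. Every pair lying in one of these intervals is compatible with the lace.

For nonnegative symmetric invariant kernels $k_1,\dots,k_{2N-1}$, called \emph{lines}, define
\[
\mathsf D(k_1,\dots,k_{2N-1}):=\sum_{x_1,\dots,x_{N-1}}k_1(x_1,x_2)\prod_{i=1}^{N-1}k_{2i}(x_i,x_{i+1})\,k_{2i+1}(x_i,x_{i+2}),
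\]
where $x_N=x_{N+1}=o$. In \eqref{e.laces}, keep only the compatible pairs inside the $2N-1$ intervals, and put $x_i=\omega_{s_i}=\omega_{t_i}$. We see that laces with $N\geqslant2$ pairs contribute at most $\beta^N\mathsf D$ to $\|\bar\Pi_z\|_1$. Here $k_3,k_5,\dots,k_{2N-3}$ equal $G_z$, and the other $N+1$ lines equal $H_z$. The path runs from $x_1$ to $x_N$, and its $j$th piece is summed in $k_j$. The next lemma is the version for invariant kernels of the usual estimate \cite[Section 5.4]{MS}.

\begin{lem}\label{l.diagram}
For each $l$ we have $\mathsf D(k_1,\dots,k_{2N-1})\leqslant\|k_l\|_\infty\prod_{j\neq l}\|k_j\|_2$.
\end{lem}

\begin{proof}
Define invariant kernels by $u_1=k_1$ and
\[
u_{2i}(x,y)=u_{2i-1}(x,y)k_{2i}(x,y),\qquad u_{2i+1}=u_{2i}^{T}\,k_{2i+1}.
\]
Then $\mathsf D=u_{2N-1}(o,o)$. For $j<l$, estimate $u_j$ in $\ell^2$ if $j$ is odd and in $\ell^1$ if $j$ is even. For $j\geqslant l$, estimate $u_j$ in $\ell^\infty$ if $j$ is odd and in $\ell^2$ if $j$ is even. Each step costs a factor $\|k_j\|_2$, except for step $l$, which costs $\|k_l\|_\infty$.
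\end{proof}

\begin{lem}\label{l.bounds}
Suppose that $z<z_c$ and $\theta(z)\leqslant1/10$. Then \eqref{e.time} holds, and every invariant pseudometric $\rho$ satisfies
\begin{equation}\label{e.rhoPi}
\|\rho^2\bar\Pi_z\|_1\leqslant\frac{\|\rho^2G_z\|_\infty}{8\|G_z\|_2^2}<\infty .
\end{equation}
\end{lem}

\begin{proof}
We drop the subscript $z$. For the lace $\{0m\}$, cut the path at any of its $m-1$ interior times. Since $m\leqslant2(m-1)$, these laces contribute at most $2\beta H^2(o,o)\leqslant2\theta$ to \eqref{e.time}. They contribute nothing to \eqref{e.rhoPi}, because the path is closed.

Let $N\geqslant2$. Since $\|H\|_2\leqslant\|G\|_2$, for each $l$ we have
\begin{equation}\label{e.lines}
\beta^N\prod_{j\neq l}\|k_j\|_2\leqslant\beta^N\|H\|_2^N\|G\|_2^{N-2}=\theta^N\|G\|_2^{-2}.
\end{equation}
The length $m$ is the sum of the lengths of the $2N-1$ pieces. Weighting one line by its length replaces it with $\sum nz^nC_n\leqslant HG$, and $\|HG\|_\infty\leqslant\|G\|_2^2$. By Lemma \ref{l.diagram}, the left side of \eqref{e.time} is at most
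\[
2\theta+\sum_{N\geqslant2}(2N-1)\theta^N\leqslant\tfrac14 .
\]
Similarly, $\rho(x_1,x_N)^2$ is at most $2N-1$ times the sum of the values of $\rho^2$ on the lines. This gives the first inequality in \eqref{e.rhoPi}, as $\sum_{N\geqslant2}(2N-1)^2\theta^N\leqslant1/8$. Finally $\rho\leqslant C_\rho d$ by invariance, and $\|d^2G\|_\infty\leqslant\sum n^2z^nc_n<\infty$.
\end{proof}

The following lemma takes the place of Fourier analysis.

\begin{lem}\label{l.comm}
Let $K$ be a symmetric invariant kernel with $\|K\|_1<\infty$. Suppose that $I-K$ has a bounded inverse $G\succeq0$. Then, for every invariant pseudometric $\rho$,
\[
\|\rho^2G\|_\infty\leqslant2\|G\|_2^2\,\|\rho^2K\|_1 .
\]
\end{lem}

\begin{proof}
Let $\phi$ be a bounded function on $V$ which is $1$-Lipschitz for $\rho$. For an operator $L$, let $\partial L$ be its commutator with multiplication by $\phi$, so that $\partial L(x,y)=(\phi(x)-\phi(y))L(x,y)$. Then $\partial G=G(\partial K)G$ and $(\partial K)^*=-\partial K$. Applying $\partial$ once more,
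\[
\partial^2G=E-2P,\qquad E:=G(\partial^2K)G,\qquad P:=G(\partial K)^*G(\partial K)G\succeq0 .
\]
Let $\kappa=\|G\|_2^2\|\rho^2K\|_1$. Schur's test gives $\|\partial^2K\|_\op\leqslant\|\rho^2K\|_1$, and hence $|E(x,y)|\leqslant\kappa$ for all $x,y$. The kernel $\partial^2G$ vanishes on the diagonal, so $2P(x,x)=E(x,x)\leqslant\kappa$ for all $x$. Since $P\succeq0$, it follows that $2|P(x,y)|\leqslant\kappa$. Thus
\[
(\phi(o)-\phi(y))^2|G(o,y)|\leqslant2\kappa .
\]
It remains to take $\phi=\min(\rho(o,\cdot),\rho(o,y))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.conv}]
We use a continuity argument, as in \cite[Chapter 5]{Sl06}. Suppose that $z<z_c$ and $\theta(z)\leqslant1/10$. We prove all assertions at $z$, and we show that in fact $\theta(z)<0.07$.

The function $\theta$ is increasing, so Lemma \ref{l.bounds} gives \eqref{e.time} at every $t\leqslant z$. Summing \eqref{e.lace} gives $G_t=I+G_tJ_t$. By symmetry $G_t=(I-J_t)^{-1}$, and taking row sums gives $1-\widehat J_t=\chi(t)^{-1}$. The operators $G_t$ are self-adjoint, invertible and norm continuous in $t$, with $G_0=I$. Hence $G_z\succeq0$. Lemmas \ref{l.bounds} and \ref{l.comm} now give
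\[
\|\rho^2\bar\Pi_z\|_1\leqslant\tfrac14\|\rho^2J_z\|_1\leqslant\tfrac z4\|\rho^2D\|_1+\tfrac14\|\rho^2\bar\Pi_z\|_1 .
\]
The left side is finite, so \eqref{e.space} follows.

Normalize the Haar measure of $\mathcal A$ so that the stabilizer of $o$ has mass one. For $f\in\ell^2(V)$ set
\[
\rho_f(x,y)^2:=\int_{\mathcal A}\big(f(gx)-f(gy)\big)^2\,dg .
\]
By unimodularity $\rho_f$ is an invariant pseudometric, and $\|\rho_f^2K\|_1=2\mathcal E_K(f)$ for every invariant $K\geqslant0$. So \eqref{e.space} gives $|\mathcal E_{\Pi_z}(f)|\leqslant\frac z3\mathcal E_D(f)$, which proves \eqref{e.ir}.

By \eqref{e.time}, $z+\chi(z)^{-1}=1-\widehat\Pi_z$ lies in $[3/4,5/4]$. Since $I-D\preceq2I$, it follows from \eqref{e.ir} that
\[
F:=G_z^{-1}\succeq\tfrac14(I-D).
\]
Let $G'=F^{-1}\one_{(0,1/8)}(F)$ and $G''=G_z-G'$. Then $\|G''\|_\op\leqslant8$. By Lemma \ref{l.trace},
\[
\|G'\|_2^2\leqslant16\int_{\lambda>1/2}(1-\lambda)^{-2}\mu(d\lambda)\leqslant64\mathcal B .
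\]
Cutting off the first step of a path gives $0\leqslant H_z\leqslant zDG_z$. Therefore
\[
\|H_z\|_2\leqslant\tfrac54\big(\|G'\|_2+8\|D\|_2\big)\leqslant20\sqrt{\mathcal B}.
\]
Since $\|G_z\|_2\leqslant1+\|H_z\|_2$ and $\beta\leqslant1$, Assumption \ref{a.small} yields
\[
\theta(z)\leqslant20\sqrt{\beta\mathcal B}+400\,\beta\mathcal B<0.07 .
\]

The function $\theta$ is continuous on $[0,z_c)$, it vanishes at $0$, and we have shown that it takes no value in $[0.07,0.1]$. So $\theta<0.07$ on $[0,z_c)$, and the theorem holds for $z<z_c$. The bound on $\theta$ and the inequalities \eqref{e.time} and \eqref{e.space} extend to $z_c$ by monotone convergence.
\end{proof}

\subsection{The Proof of Lemma \ref{l.tail}}\label{s.prooftail}
We work at $z=z_c$. Only laces with $N\geqslant2$ pairs contribute. In the diagram $\mathsf D$, the even-numbered lines connect $x_1$ to $x_N$, and so do the odd-numbered lines. Each of these two families has at most $N$ members. Hence, if $d(x_1,x_N)\geqslant r$, then one odd line and one even line both have displacement at least $r/N$.

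Apply Lemma \ref{l.diagram} with the $\ell^\infty$ norm on this odd line. By Lemma \ref{l.upper}, that norm is at most $C(r/N)^{2-Q}$. The even line is $\one_{d\geqslant r/N}H$. Using \eqref{e.lines} and $\theta\leqslant1/10$, we find
\[
r^{Q-2}\,\|\one_{d\geqslant r}\bar\Pi_{z_c}\|_1\leqslant C\sum_{N\geqslant2}N^{Q}\,10^{-N}\,\frac{\|\one_{d\geqslant r/N}H\|_2}{\|H\|_2}.
\]
The right side tends to zero by dominated convergence. \qed

\end{document}
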